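# Asymptotic minimax regression over orthogonal orbits: an exact formula for every regression function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic minimax prediction risk over all rotations of an arbitrary regression function of $d$ Gaussian predictors, for sample sizes $n=o(d^2)$. This is also the smallest risk that any orthogonally equivariant method can have at that function. The risk is read off from a variational problem that involves a single observation and a log-determinant penalty. No smoothness, sparsity or index structure is assumed, and the approximation is uniform over functions with a bounded fourth moment. For linear functions the formula reduces to the Marčenko–Pastur risk of ridge regression. For multi-index models with orthonormal index vectors it proves the replica formula for any sublinear number of indices and any link, which may change with $d$.

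## 1. Introduction

Suppose that we observe $D_n=(x_i,y_i)_{i\le n}$, where
$$y_i=f(Ux_i)+\varepsilon_i,\qquad x_i\sim N(0,I_d),\qquad \varepsilon_i\sim N(0,1). \tag{1}$$
The predictors and errors are independent, $f:\mathbb R^d\to\mathbb R$ is measurable, and $U$ is an unknown element of the orthogonal group $\mathcal O(d)$.

If $f$ is linear, its rotations form a sphere. Dicker (2016) showed that ridge regression is asymptotically minimax over this sphere and asymptotically optimal among orthogonally equivariant estimators. He also computed its risk when $d/n\to\rho$.

Many nonlinear methods are orthogonally equivariant too. Examples are inner-product kernel methods, nearest neighbours, and fully connected networks trained by gradient descent from an isotropic Gaussian initialization. It is therefore natural to ask for the best risk that any such method can achieve at a given nonlinear $f$. We answer this question for every $f$ with a bounded fourth moment, when $n=o(d^2)$.

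### 1.1 Statement of problem

Let $x\sim N(0,I_d)$ be a new predictor. An estimator $\hat f$ has risk $\mathcal R(\hat f,g)=E\{\hat f(x;D_n)-g(x)\}^2$ when the true regression function is $g$. The minimax risk over the orbit of $f$ is
$$r_n=r_n(f)=\inf_{\hat f}\ \sup_{U\in\mathcal O(d)}\mathcal R(\hat f,f\circ U).$$
We seek an asymptotically exact expression for $r_n$. Throughout, $z\sim N(0,I_d)$ and $Ef(z)^4\le B$ for a fixed $B\ge1$.

### 1.2 Overview of results

*Section 2: An equivalent Bayes problem.* The minimax risk is the Bayes risk under the Haar prior on $U$. Theorem 1 evaluates the information that the data contain about $U$. It applies to classification as well as regression.

*Section 3: Asymptotic minimax risk.* Theorem 2 shows that the same variational problem determines $r_n$.

*Section 4: Index models and ridge regression.* We recover the risk of ridge regression and solve two nonlinear examples with $d\ll n\ll d^2$ in closed form.

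Proofs are in the appendices.

*Note on asymptotics.* Limits are taken as $d\to\infty$ with $n/d^2\to0$. The function $f=f_d$ may change arbitrarily with $d$, so all statements are uniform in $f$.

### 1.3 Relationship to existing work

Sharp minimax theory in the tradition of Pinsker (1980), including Dicker (2016), concerns linear problems. Lower bounds for equivariant methods were obtained by Ng (2004), Li, Zhang and Arora (2021), Abbe and Boix-Adserà (2022) and Ghosh et al. (2026). They treat particular targets or particular classes of algorithms, and they do not give the exact risk. Ghorbani et al. (2021) computed the risk of inner-product kernel methods for general targets.

The closest results concern index models, in which $f$ depends on $k$ linear forms. The replica method predicts a variational formula for these models (Schwarze, 1993). Barbier et al. (2019) proved it for $k=1$. Aubin et al. (2018) proved it for fixed $k$, under a technical assumption that they note can be avoided by later methods (Reeves, 2020). In these theorems the link is fixed and $n$ is proportional to $d$. Our functional is the analogue of theirs for a spherical prior.

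The regime $1\ll k\ll d$ has been studied by non-rigorous replica calculations (Pérez Ortiz et al., 2025). In the related problem of matrix factorization, Barbier, Ko and Rahman (2024) treat rank $o(\sqrt{\log d})$. The contribution here is a single formula for arbitrary functions at all subquadratic sample sizes.

Several ideas in the proof come from elsewhere. The reduction in Appendix B.1 uses the energy increment of Frieze and Kannan (1999) and an inequality in the spirit of Chang's lemma (Chang, 2002). Appendix B.2 uses Maurey's sampling argument and a maximum principle suggested by the Hamilton–Jacobi approach (Chen, Mourrat and Xia, 2022). Appendix B.3 replaces the interpolation of Barbier et al. (2019) by a discrete comparison that needs no smoothness.

### 1.4 Distributional assumptions

The isotropic Gaussian design is used throughout. The estimator that attains $r_n$ is a posterior mean that knows $f$ up to rotation. Thus $r_n$ is a benchmark, and we make no claim about adaptation or computation.

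We prove nothing for $n\asymp d^2$. At that scale full-rank quadratic forms become learnable, and the available formulas have a different form (Maillard et al., 2024).

## 2. An equivalent Bayes problem

### 2.1 Haar measure and equivariance

An estimator is *orthogonally equivariant* if its prediction is unchanged when $x,x_1,\dots,x_n$ are all multiplied by the same orthogonal matrix. For a randomized estimator this is required in distribution. From now on $U$ has the Haar distribution.

**Proposition 1.**
$$r_n=E\operatorname{Var}\{f(Ux)\mid x,D_n\}=\min\{\mathcal R(\hat f,f):\hat f\text{ is orthogonally equivariant}\}.$$

### 2.2 The information in the data

We allow $y_i$ to be drawn from a general conditional law, or *channel*, $w(\cdot\mid Ux_i)$. Write $(z,y)$ for a generic pair with $y\sim w(\cdot\mid z)$.

Call a sequence of channels *quantizable* if, for every $\epsilon>0$, there is a function $[y]$ of $y$ such that $I(z;y\mid[y])\le\epsilon$ and the number of values of $[y]$ is bounded in $d$. Channels with a fixed finite output alphabet are quantizable. So is (1), by Lemma C.5.

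For a symmetric $d\times d$ matrix $Q$ with $0\preceq Q\prec I$, and an independent $\xi\sim N(0,I_d)$, define
$$S_Q=Q^{1/2}z+(I-Q)^{1/2}\xi,\qquad i(Q)=I(z;y\mid S_Q,\|z\|),$$
$$c(Q)=-\operatorname{tr}Q-\log\det(I-Q),$$
$$F_n(Q)=i(Q)+\frac{d}{2n}\,c(Q),\qquad F_n^*=\inf_QF_n(Q). \tag{2}$$

**Theorem 1.** *For every quantizable sequence of channels and $n=o(d^2)$,*
$$\frac1n I(U;D_n)-F_n^*\to0 .$$

The vector $S_Q$ represents what the training data reveal about $Ux$ at a new point $x$, and $(d/2)c(Q)$ is the price of that knowledge. The norm appears because $\|Ux\|=\|x\|$ is always known. The minimizing $Q$ selects the directions that are learned, and the precision for each.

## 3. Asymptotic minimax risk

Return to model (1) and put
$$e(Q)=E\operatorname{Var}\{f(z)\mid S_Q,\|z\|\},\qquad e_{n,\delta}=\inf\{e(Q):F_n(Q)\le F_n^*+\delta^4\}.$$

**Theorem 2.** *Fix $\delta\in(0,1)$, and let $n\to\infty$ with $n=o(d^2)$. There is a constant $C$, depending only on $B$, such that*
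$$r_{\lceil(1+\delta)n\rceil}-C\delta-o(1)\ \le\ e_{n,\delta}\ \le\ r_n+C\delta+o(1).$$

The slack in the sample size allows for jumps of the learning curve, which do occur (Corollary 2(c)). It can be removed away from the jumps.

**Corollary 1.** *Let $n\to\infty$ with $n=o(d^2)$.*

*(a) For each $d$ there are at most $\sqrt{B/\delta}$ intervals of the form $[m,(1+\delta)m+1]$ such that $|r_n-e_{n,\delta}|\le C\sqrt\delta+o(1)$ for $n$ outside them.*

*(b) Suppose that $e(Q_d)\to e_\infty$ whenever $F_n(Q_d)-F_n^*\to0$. Then $r_n\to e_\infty$.*

## 4. Index models and ridge regression

**Proposition 2.** *Suppose that the channel depends only on $(z_1,\dots,z_k)$, where $k=o(d)$. Then Theorems 1 and 2 and Corollary 1 also hold with $z$ replaced by $(z_1,\dots,z_k)$, with $Q$ ranging over $k\times k$ matrices, and with the norm omitted from $i$ and $e$.*

**Corollary 2.**

*(a) If $f(z)=\tau z_1$ and $d/n\to\rho\in(0,\infty)$, then*
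$$r_n\to\frac1{2\rho}\Big[\tau^2(\rho-1)-\rho+\sqrt{\{\tau^2(\rho-1)-\rho\}^2+4\rho^2\tau^2}\Big].$$

*(b) Let $f(z)=(2k)^{-1/2}\sum_{j\le k}(z_j^2-1)$, where $k\to\infty$ and $k=o(d)$. If $n/(kd)\to a\in(0,\infty)$, then*
$$r_n\to1-\Big(a-\sqrt{(a-1)^2+1}\Big)_+^2 .$$

*(c) Let $f(z)=\cos(\omega z_1)$, where $\omega\to\infty$ and $\log\omega=o(d)$. Put $I_0=I(\cos\vartheta;\cos\vartheta+\varepsilon)$, with $\vartheta$ uniform on $[0,2\pi]$. If $n/(d\log\omega)\to a\in(0,\infty)$, then $r_n\to1/2$ for $a<1/I_0$ and $r_n\to0$ for $a>1/I_0$.*

The limit in (a) is Dicker's ridge risk, obtained here without the Marčenko–Pastur law. In (b), no equivariant method improves on the null estimator until $n$ reaches $kd$. In (c), the optimal risk falls from its trivial value to zero at $n=d\log\omega/I_0$.

## Appendix A

This appendix proves everything except Theorem 1.

**Proof of Proposition 1.** The design is orthogonally invariant, so an equivariant estimator has constant risk on the orbit. Its risk at $f$ is therefore at least the Bayes risk. The posterior mean is equivariant and attains the Bayes risk. A Bayes rule with constant risk is minimax. ∎

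**Proof of Theorem 2.** For $s\in(0,1]$, call $y'=\sqrt s f(z)+\varepsilon$ a *weak* observation. It can be simulated from an ordinary one.

The derivative of $I(f;y'\mid\mathcal G)$ in $s$ is half the minimum mean squared error. The derivative of that error is minus the mean squared posterior variance (Guo et al., 2011). Hence, for any $\sigma$-field $\mathcal G$ independent of the new noise,
$$\frac s2E\operatorname{Var}(f\mid\mathcal G)-\frac{s^2B}4\le I(f;y'\mid\mathcal G)\le\frac s2E\operatorname{Var}(f\mid\mathcal G). \tag{3}$$

Let $I(n,n')$ be the information about $U$ in $n$ ordinary and $n'=O(n)$ weak observations. Let $i_s$ be the function $i$ for the weak channel. Apply Theorem 1, with sample size $n+n'$, to the channel that is weak with probability $n'/(n+n')$ and reports its type. The number of weak observations fluctuates by $O(\sqrt n)$, and each observation carries bounded information. Therefore
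$$I(n,n')-I(n,0)=\inf_Q\{nF_n(Q)+n'i_s(Q)\}-nF_n^*+o(n). \tag{4}$$
By the chain rule, (3) and Proposition 1, the left side lies between $n'(sr_{n+n'}/2-s^2B/4)$ and $n'sr_n/2$.

First take $n'=\lceil\delta n\rceil$ and $s=\delta^2$. By (3), the right side of (4) is at most $n\delta^4+n'se_{n,\delta}/2+o(n)$. This gives
$$r_{n+n'}\le e_{n,\delta}+2\delta+\delta^2B/2+o(1).$$

Next take $n'=n$ and $s=\delta^4/\sqrt B$. A near-minimizer $Q$ in (4) satisfies
$$F_n(Q)-F_n^*+i_s(Q)\le sr_n/2+o(1).$$
Since $r_n\le\sqrt B$, we have $F_n(Q)\le F_n^*+\delta^4$ for large $d$. By (3), $e(Q)\le r_n+sB/2+o(1)$. ∎

**Proof of Corollary 1.** The risk $r_n$ is nonincreasing in $n$ and at most $\sqrt B$. Cover greedily, from the left, the integers $n$ with $r_n-r_{\lceil(1+\delta)n\rceil}>\sqrt\delta$. This uses at most $\sqrt{B/\delta}$ intervals, and (a) follows.

For (b), let $n_-=\lfloor n/(1+\delta)\rfloor$. Theorem 2 gives
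$$e_{n,\delta}-C\delta-o(1)\le r_n\le e_{n_-,\delta}+C\delta+o(1).$$
We have $F_n\le F_{n_-}\le(n/n_-)F_n$, and $F_n^*$ is bounded. So a $\delta^4$-minimizer of $F_{n_-}$ is an $O(\delta)$-minimizer of $F_n$. Let $\delta\to0$. ∎

**Proof of Proposition 2.** It suffices to show that the two infima differ by $o(1)$ for every quantizable channel, since the proofs above use nothing else about (2). We may assume a finite alphabet, as at the start of Appendix B.

By Lemma B.1 we may restrict (2) to matrices $Q$ of rank $o(d)$. For these, Lemmas C.1 and C.2 allow the norm to be omitted. If $\bar Q$ is the leading $k\times k$ block of $Q$, then $(z_1,\dots,z_k)$ has conditional covariance $I-\bar Q$ given $S_Q$. Thus $i$ depends only on $\bar Q$. Finally, $c(\bar Q)\le c(Q)$ by interlacing, with equality when $Q$ vanishes outside the block. ∎

**Proof of Corollary 2.** We use Proposition 2 and Corollary 1(b).

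(a) Here $e=\tau^2(1-q)$, and the limiting functional is $\frac12\log(1+e)+\frac\rho2c(q)$. Its unique minimizer solves $\tau^2e=\rho(\tau^2-e)(1+e)$. The stated limit is the positive root.

(b) By symmetry we may take $Q$ diagonal. Put $u=\operatorname{tr}Q^2/k$. Given $S_Q$, the centred value of $f$ is
$$(2k)^{-1/2}\sum_j\Big\{(1-q_j)(\xi_j^2-1)+2\sqrt{q_j(1-q_j)}\,(S_Q)_j\,\xi_j\Big\},$$
with independent standard normal $\xi_j$. Hence $e(Q)=1-u$. Lyapunov's theorem and the continuity used in Lemma C.5 give $i(Q)=\frac12\log(2-u)+o(1)$, uniformly in $Q$.

The scalar function $c(q)$ is convex in $q^2$. So $c(Q)\ge kc(\sqrt u)$, with equality for scalar matrices. It remains to minimize $\frac12\log(2-q^2)+c(q)/(2a)$. Its derivative has the sign of $2-q^2-2a(1-q)$, so the unique minimizer is $(a-\sqrt{(a-1)^2+1})_+$.

(c) Given $S_q$, the phase $\omega z_1$ has variance $u=\omega^2(1-q)$. If $u\to\infty$, then $i\to I_0$ and $e\to1/2$. If $u$ has a finite limit, the penalty in (2) is at least $1/a-o(1)$. In that case $i\to0$ only when $u\to0$, which also gives $e\to0$.

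The choices $q=0$ and $u=1/\log\omega$ now show that $F_n^*\to\min(I_0,1/a)$. Near-minimizers have $u\to\infty$ if $I_0<1/a$, and $u\to0$ if $I_0>1/a$. ∎

## Appendix B

This appendix proves Theorem 1. Let $X$ be the matrix with columns $x_i$, let $\mathbf y=(y_i)$, and set
$$\alpha=n/d=o(d),\qquad J=I(X;\mathbf y),\qquad \Psi(Q)=I(y;S_Q,\|z\|).$$
Then $I(U;D_n)=nI(z;y)-J$ and $i(Q)=I(z;y)-\Psi(Q)$. The theorem is thus equivalent to
$$J=\sup_Q\Big\{n\Psi(Q)-\frac d2c(Q)\Big\}+o(n). \tag{5}$$

Replacing $y$ by $[y]$ changes $J/n$ and $\Psi$ by at most $I(z;y\mid[y])$. We therefore assume a fixed finite alphabet $\mathcal Y$, and write $\gamma=\log|\mathcal Y|$. We write $\varpi$ for any modulus of continuity that depends only on $|\mathcal Y|$.

We repeatedly use the Donsker–Varadhan inequality $E_P\phi\le\mathrm{KL}(P\|P_0)+\log E_{P_0}e^\phi$.

### B.1 Reduction to an index model

**Lemma B.1.** *For $\epsilon>0$ there is a constant $K_0$ such that, for large $d$, some $Q$ of rank at most $K_0\alpha$ satisfies $F_n(Q)\le F_n^*+\epsilon$.*

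*Proof.* Choose $Q$ with $F_n(Q)\le\min\{F_n(0),F_n^*+\epsilon/2\}$. Then $\operatorname{tr}Q^2\le2c(Q)\le4\gamma\alpha$.

Fix an even integer $L$. Let $V_0$ be spanned by the eigenvectors of $Q$ with eigenvalue above $1/L$, and put $Q'=QP_{V_0}$. Then $\dim V_0\le4\gamma L^2\alpha$ and $c(Q')\le c(Q)$.

Write the component of $z$ in $V_0^\perp$ as $L^{-1/2}(g_1+\dots+g_L)$, with independent standard Gaussian $g_j$. The component of $S_Q$ in $V_0^\perp$ can be simulated from $g_1$. With $T=(y,\|z\|,P_{V_0}z)$, independence and exchangeability of the $g_j$ give
$$\Psi(Q)-\Psi(Q')\le I(T;g_1)\le\frac2LI(T;g_1,\dots,g_{L/2})\le\frac2L\big\{\gamma+I(\|z\|;g_1,\dots,g_{L/2}\mid P_{V_0}z)\big\}.$$
Let $p=\dim V_0^\perp$. The last information is at most the differential entropy of $\chi^2_p$ minus that of $\chi^2_{p-1}/2$, which is bounded in $p$. Take $L$ large. ∎

**Lemma B.2.** *Let a compact Lie group $G$ act continuously and orthogonally on a real Hilbert space. For $N>0$, let $a_N(g)$ be the supremum, over Lie subalgebras $\mathfrak h$ of codimension at most $N$, of the norm of the projection of $g$ onto the vectors fixed by $\exp\mathfrak h$. For Haar distributed $O\in G$ and all vectors $g,h$,*
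$$\log Ee^{\langle h,Og\rangle}\le\|h\|\,a_N(g)+\frac{\|h\|^2\|g\|^2}{2N}.$$

*Proof.* By the Peter–Weyl theorem and approximation, we may assume finite dimension. Suppose $h\ne0$. Put $\Lambda(v)=\log Ee^{\langle h,Ov\rangle}$ and $b=\|h\|^2/(2N)$. Let $v$ maximize $\Lambda(v)-b\|v\|^2$ over the convex hull of the orbit of $g$.

For $A$ in the Lie algebra, the curve $t\mapsto\cosh(\sqrt tA)v$, $t\ge0$, stays in this hull. Hence $\langle\nabla\Lambda(v)-2bv,A^2v\rangle\le0$. Invariance of $\Lambda$ gives $\langle\nabla\Lambda(v),A^2v\rangle=-\nabla^2\Lambda(v)[Av,Av]$. Therefore
$$\nabla^2\Lambda(v)[Av,Av]\ge2b\|Av\|^2 .$$
The Hessian is a covariance matrix with trace at most $\|h\|^2$. So the vectors $Av$ span at most $N$ dimensions, and the stabilizer of $v$ has codimension at most $N$.

Some $O$ satisfies $\langle Og,v\rangle\ge\|v\|^2$. Using a conjugate of the stabilizer, we get $\|v\|\le a_N(g)$. Finally, $\Lambda(g)\le\Lambda(v)+b\|g\|^2\le\|h\|\|v\|+b\|g\|^2$. ∎

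**Lemma B.3.** *For $p\ge4$, a subalgebra $\mathfrak h\subset\mathfrak{so}(p)$ of codimension at most $N$ contains $\mathfrak{so}(E)$ for a subspace $E\subset\mathbb R^p$ of codimension at most $16N/p$.*

*Proof.* Let $M\in\mathfrak h^\perp$ have rank $m$. Since $[\mathfrak h,M]\subset\mathfrak h^\perp$, the map $\operatorname{ad}M$ has rank at most $2N$. The centralizer of $M$ has dimension at most $\binom{p-m}2+m^2/4$. Thus
$$2N\ge m(p-1/2-3m/4)\ge mp/8 .$$

Following Flanders (1962), choose $M_0\in\mathfrak h^\perp$ of maximal rank, and let $E=\ker M_0$. For $M\in\mathfrak h^\perp$ and small $t$, the Schur complement of $M_0+tM$ on $E$ must vanish. It equals $tM_{EE}+O(t^2)$, so $M_{EE}=0$. Hence $\mathfrak{so}(E)\subset\mathfrak h$. ∎

For a subspace $V$, let $w_V=E\{w(\cdot\mid z)\mid P_Vz,\|z\|\}$. This is again a channel.

**Lemma B.4.** *Given $\epsilon>0$ and $K_0$, there is a constant $K$ with the following property. For large $d$, every subspace $V_0$ with $\dim V_0\le K_0\alpha$ lies in a subspace $V$ with $\dim V\le K\alpha$ and $|J(w)-J(w_V)|\le\epsilon n$.*

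*Proof.* Regard $w$ as an $\mathbb R^{\mathcal Y}$-valued $L^2$ function of $z$, of norm at most one. Fix $\eta>0$. Starting from $V_0$, repeatedly add at most $32\alpha/\eta^2$ dimensions, as long as this can change $w_V$ by more than $\eta$ in norm. The changes are orthogonal, so there are at most $\eta^{-2}$ steps. The final space has $\dim V\le(K_0+32\eta^{-4})\alpha=o(d)$.

Take $g=w-w_V$, $G=\mathcal O(V^\perp)$ and $N=n/\eta^2$. The projection of $g$ onto the $SO(E)$-invariant functions is $w_{E^\perp}-w_V$. Lemma B.3 and the stopping rule give $a_N(g)\le\eta$.

Write $U=OU_0$, with independent Haar elements $O\in G$ and $U_0\in\mathcal O(d)$. Given $(U_0,X,y_1,\dots,y_t)$, the law of $y_{t+1}$ is $w_V+h_t$ evaluated at $U_0x_{t+1}$, where
$$h_t=E(g\circ O\mid U_0,D_t).$$
We have $I(O;D_t\mid U_0)\le n\gamma$ and $\|h_t\|\le1$. Apply Donsker–Varadhan and Lemma B.2 with $h=(n/\eta)h_t$ to obtain
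$$E\|h_t\|^2=E\langle h_t,g\circ O\rangle\le(\gamma+3/2)\eta .$$

Successive maximal couplings now produce $\mathbf y'$ such that $(X,\mathbf y')$ follows the model $w_V$ and $P(y_t\ne y_t')=O(\sqrt\eta)$. Apply Lemma C.1(b), with $\eta$ small. ∎

Apply Lemma B.4 with $V_0$ equal to the range of the matrix in Lemma B.1. If $Q$ is supported on $V$, then $\Psi(Q)$ is the same for $w$ and $w_V$. It therefore suffices to prove (5) for $w_V$, with the supremum restricted to such $Q$. This is trivial when $V=\{0\}$.

For the rest of this appendix, we thus assume
$$y_i\sim w(\cdot\mid Ux_i,\|x_i\|),\qquad 1\le k\le K\alpha,$$
where $K$ is fixed and $U$ is a Haar $k\times d$ *frame*, that is, $UU^T=I_k$. All matrices $Q$ are $k\times k$, and $F^*\le\gamma$ denotes the infimum of $F_n$ over them. Note that
$$k=o(d),\qquad kd\le Kn,\qquad k^2=o(n).$$
Extend $w$ measurably to all values of its two arguments. By Lemmas C.1 and C.2, making the norm independent of the indices changes $i(Q)$ and $\Psi(Q)$ by $o(1)$, uniformly in $Q$.

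### B.2 The lower bound on $I(U;D_n)$

Fix $\kappa\in(0,1/4)$, and put
$$\lambda=\sqrt{d/k},\qquad\theta_t=1-\kappa-(1-2\kappa)t/n,\qquad0\le t\le n.$$
Then $\lambda\to\infty$ and $\lambda k=o(d)$.

For a $k\times k$ matrix $R\succeq0$, introduce the side observation $Y=\sqrt d\,RU+R^{1/2}Z$, where $Z$ is a standard Gaussian matrix. Let $P_{t,R}$ be the law of $(U,D_t,Y)$. For an *arbitrary* law $P$ of this triple, define
$$\mathcal L_t(R,P)=I_P(U;D_t,Y)+\lambda\,\mathrm{KL}(P\|P_{t,R})-\frac d2\theta_t\log\det(I+R/\theta_t),$$
and let $\ell_t=\inf_{R,P}\mathcal L_t(R,P)$. Taking $R=0$ and $P=P_{t,0}$ gives $\ell_t\le I(U;D_t)\le n\gamma$.

All error terms in this subsection are uniform in $t$, $R$ and $P$. Constants may depend on $\kappa$, $K$ and $\gamma$.

**Lemma B.5.**
$$\mathcal L_t(R,P)\ge\frac d2\Big(1-\theta_t-\frac kd\Big)\log\det(I+R)-\frac{(1-\theta_t)kd}2-o(n).$$

*Proof.* We may take $R=\operatorname{diag}(R_j)$. Let $u_j$ and $Y_j$ be the rows of $U$ and $Y$, and put
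$$v_j=(1+R_j)\Big\|u_j-\frac{Y_j}{(1+R_j)\sqrt d}\Big\|^2 .$$
Lemma C.3 and Jensen's inequality give
$$I_P(U;Y)+\mathrm{KL}(P_U\|\mathrm{Haar})=E_P\mathrm{KL}(P_{U\mid Y}\|\mathrm{Haar})\ge\frac{d-k}2\Big\{\log\det(I+R)-E_P\sum_j(v_j-1)\Big\}.$$

Under $P_{t,R}$ and given $U$, the variables $dv_j$ are independent scaled noncentral chi-squared variables. They satisfy $\log Ee^{sd(v_j-1)}\le Cds^2$ for $0\le s\le1/4$. Donsker–Varadhan with $s=1/\lambda$ yields
$$d\,E_P\sum_j(v_j-1)\le\lambda\,\mathrm{KL}(P\|P_{t,R})+Ckd/\lambda .$$
Combine these bounds with $\theta\log(1+r/\theta)\le\theta\log(1+r)+1-\theta$. ∎

The next lemma says that, at a near-minimizer, prediction cannot be better than the variational problem allows.

**Lemma B.6.** *Suppose that $\mathcal L_t(R,P)\le\ell_t+\gamma$. Write $\mathcal D=(D_t,Y)$ and $\Sigma_R=(I+R/\theta_t)^{-1}$. Let $(U,\mathcal D)\sim P$, and let $(x,y)$ be a fresh observation from the model given $U$. Then*
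$$I(U;y\mid x,\mathcal D)+\frac{1-2\kappa}{2\alpha}c(I-\Sigma_R)\ge(1-2\kappa)F^*-o(1).$$

*Proof.* Write $\theta=\theta_t$. Lemma B.5 gives $\log\det\Sigma_R^{-1}=O(\alpha)$.

Fix $L$. Draw $\mathbf U=(U_1,\dots,U_L)$ independently from the posterior $P(\cdot\mid\mathcal D)$, conditionally independently of $U$. Let $\mathcal E$ be the span of all their rows, and set
$$\Sigma=I-UP_{\mathcal E}U^T .$$

*Step 1: prediction.* The predictive law of $y$ given $(x,\mathcal D,\mathbf U)$ is within $L^{-1/2}$, in $L^2$, of $L^{-1}\sum_lw(\cdot\mid U_lx,\|x\|)$. This average is a function of $(P_{\mathcal E}x,\|x\|,\mathbf U)$. Hence
$$H(y\mid x,\mathcal D)\ge H(y\mid P_{\mathcal E}x,\|x\|,\mathbf U,U)-\varpi(L^{-1/2}).$$
Given $(U,\mathbf U)$, the pair $(Ux,P_{\mathcal E}x)$ is Gaussian, and $\operatorname{Cov}(Ux\mid P_{\mathcal E}x)=\Sigma$. The pair depends on $o(d)$ coordinates of $x$, so Lemma C.2 applies. We obtain
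$$I(U;y\mid x,\mathcal D)\ge E\,i(I-\Sigma)-\varpi(L^{-1/2})-o(1). \tag{6}$$

*Step 2: use of minimality.* Let $\Delta\succeq0$ be any discrete random matrix determined by $(U,\mathbf U)$. Generate $Y_\Delta=\sqrt d\,\Delta U+\Delta^{1/2}Z'$ with fresh noise. For a fixed value of $\Delta$, replacing $Y$ by $Y+Y_\Delta$ maps $P_{t,R}$ to $P_{t,R+\Delta}$.

Use $R+\Delta$, together with the conditional law of $(U,D_t,Y+Y_\Delta)$ given $\Delta$, as a competitor in the definition of $\ell_t$. Conditioning on $\Delta$ raises the information and the divergence by at most $H(\Delta)$ each, on average. By data processing,
$$\frac d2\theta\,E\log\det(I+\Sigma_R\Delta/\theta)\le I(U;Y_\Delta\mid\mathcal D,\Delta)+(\lambda+1)H(\Delta)+\gamma .$$

Since $U$ and $\mathbf U$ are independent given $\mathcal D$,
$$I(\mathbf U;Y_\Delta\mid\mathcal D,\Delta)\le I(\mathbf U;U,\Delta\mid\mathcal D)\le H(\Delta).$$
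We may therefore also condition on $\mathbf U$, at a cost of $H(\Delta)$.

Now split $Y_\Delta$ along $\mathcal E^\perp$ and $\mathcal E$, and use the Gaussian maximum entropy bound. The first part carries information at most $(d/2)E\operatorname{tr}(\Delta\Sigma)$. The second has at most $Lk$ columns and carries at most $(Lk/2)E\log\det\{I+d\Delta/(Lk)\}$. Since $k^2\log(d/k)=o(n)$, we conclude that
$$\frac d2E\big\{\theta\log\det(I+\Sigma_R\Delta/\theta)-\operatorname{tr}(\Delta\Sigma)\big\}\le(\lambda+2)H(\Delta)+\frac{Lk}2E\log\det(I+\Delta)+o(n). \tag{7}$$

*Step 3: choice of $\Delta$.* Write $\Sigma_R^{-1/2}\Sigma\Sigma_R^{-1/2}=O\operatorname{diag}(s_j)O^T$, and put
$$T=\sum_{s_j<1}\log(1/s_j),\qquad G=\sum_{s_j<1}(s_j-1-\log s_j).$$
By Cauchy–Schwarz, $T\le G+\sqrt{2kG}$. Also $T\le G+k$. We claim that $ET=o(\alpha)$.

In this step, first replace each $s_j$ by $\max(s_j,s_0)$ for some $s_0>0$, so that all expectations are finite. The bounds below do not depend on $s_0$, and monotone convergence removes the truncation. Define
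$$\Delta_0=\theta\,\Sigma_R^{-1/2}O\operatorname{diag}\{(s_j^{-1}-1)_+\}O^T\Sigma_R^{-1/2}.$$
For $\Delta_0$, the expression in braces in (7) is at least $\theta G$. Moreover,
$$\operatorname{tr}(\Delta_0\Sigma)\le k,\qquad\log\det(I+\Delta_0)\le\log\det\Sigma_R^{-1}+T .$$

Factor $\Delta_0=N_0N_0^T$, where the $k\times k$ matrix $N_0$ has orthogonal columns. For $\eta\in(0,1)$, round its entries to multiples of $\eta/\sqrt k$. Call the result $N$, and take $\Delta=NN^T$.

The rounding error has Frobenius norm at most $\eta\sqrt k$, and hence nuclear norm at most $\eta k$. The function $\log(1+s^2)$ is Lipschitz, and $\Sigma,\Sigma_R\preceq I$. So rounding changes the expression in braces, and also $\log\det(I+\Delta_0)$, by $O(\eta k)$.

An integer-valued variable $j$ has entropy at most $C\{1+E\log(1+|j|)\}$. Sum this bound over the entries of $\sqrt kN/\eta$, and use concavity within each column. This gives
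$$H(\Delta)\le C_\eta k\{k+E\log\det(I+\Delta_0)\}.$$
As $\lambda k=o(d)$, inequality (7) becomes
$$\theta\,EG\le C\eta k+o(1)(\alpha+EG).$$
Since $\eta$ is arbitrary and $k\le K\alpha$, we get $EG=o(\alpha)$. The claim follows. In particular, $\Sigma\succ0$ almost surely.

*Step 4: conclusion.* The matrix $\Sigma'=\Sigma_R^{1/2}O\operatorname{diag}\{\min(s_j,1)\}O^T\Sigma_R^{1/2}$ lies below both $\Sigma$ and $\Sigma_R$. The function $c(I-\Sigma)=\operatorname{tr}\Sigma-k-\log\det\Sigma$ is decreasing on $0\prec\Sigma\preceq I$. Hence
$$c(I-\Sigma)\le c(I-\Sigma')\le c(I-\Sigma_R)+T .$$
Combine this with (6), with $ET=o(\alpha)$, and with
$$i(Q)+(1-2\kappa)c(Q)/(2\alpha)\ge(1-2\kappa)F^*.$$
Finally, let $L\to\infty$. ∎

We now bound the increments of $\ell_t$. Choose $(R,P^+)$ with $\mathcal L_{t+1}(R,P^+)\le\ell_{t+1}+1/d$. Let $P$ be the marginal that omits the last observation $(x,y)$. Let $\delta$ be the divergence of $P^+$ from the law obtained by adding a fresh observation to $P$.

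The function $\theta\mapsto\theta\log\det(I+R/\theta)$ is concave, and its derivative at $\theta_t$ is $c(I-\Sigma_R)$. The chain rules for information and divergence therefore give
$$\ell_{t+1}+\frac1d\ge\mathcal L_t(R,P)+I_{P^+}(U;y\mid x,\mathcal D)+\lambda\delta+\frac{1-2\kappa}{2\alpha}c(I-\Sigma_R).$$

The last three terms are nonnegative. If $\mathcal L_t(R,P)>\ell_t+\gamma$ or $\lambda\delta>\gamma$, then $\ell_{t+1}-\ell_t\ge F^*-1/d$. Otherwise $\delta=o(1)$. Pinsker's inequality and Lemma C.1(a) then let us treat $(x,y)$ as fresh, and Lemma B.6 applies. In every case,
$$\ell_{t+1}-\ell_t\ge(1-2\kappa)F^*-o(1).$$

Lemma B.5 gives $\ell_0\ge-\kappa Kn/2-o(n)$. Summing over $t$ and letting $\kappa\to0$ proves
$$I(U;D_n)\ge nF^*-o(n). \tag{8}$$

### B.3 The upper bound on $I(U;D_n)$

We first compare randomly rotated predictors with the Gaussian channel $S_Q$.

**Lemma B.7.** *For $l\le M$, let $X_l$ be a standard Gaussian $b_l\times n$ matrix and $O_l$ a Haar $k\times b_l$ frame, where $k\le b_l\le b$ and $k\le n$. Let $\Omega$ be a further random variable, and suppose that all of these are independent. Put*
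$$Z_l=O_lX_l,\qquad Z=M^{-1/2}\sum_lZ_l .$$
*Let $\mathbf y\in\mathcal Y^n$ be drawn from any conditional law given $(Z,\Omega)$. For $1\le m<M$, let $S$ be obtained by passing each column of $Z$ through the channel $S_{(m/M)Q}$. Then*
$$I(\mathbf y;\Omega,X_1,\dots,X_M)\ge I(\mathbf y;\Omega,S)-\frac m2\{b\,c(Q)+k^2\}-\frac{2mn\gamma}{(M-m)^2}.$$

*Proof.* Let $S_l$ be obtained by passing the columns of $Z_l$ through $S_Q$. For $j+s\le M$, put
$$\mathcal A_{j,s}=(\Omega,X_1,\dots,X_j,S_{M-s+1},\dots,S_M),\qquad G(j,s)=I(\mathbf y;\mathcal A_{j,s}).$$
Suppose that $s\ge1$ and $j+s<M$. Define $\mu=E(Z_{j+1}\mid\mathbf y,\mathcal A_{j,s})$.

The difference $G(j,s)-G(j,s-1)$ is the mean divergence of the law of $S_{M-s+1}$, given $(\mathbf y,\mathcal A_{j,s-1})$, from the standard Gaussian law. Shifting $S_{M-s+1}$ by $v$ has the same effect on $Z$ as shifting the unobserved matrix $Z_{j+1}$ by $Q^{1/2}v$. The gradient of the log density ratio is therefore $Q^{1/2}\mu$. The Gaussian logarithmic Sobolev inequality (Gross, 1975) gives
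$$G(j,s)-G(j,s-1)\le\tfrac12E\operatorname{tr}(Q\mu\mu^T). \tag{9}$$

Similarly, $G(j+1,s)-G(j,s)$ is the mean divergence of the law of $X_{j+1}$, given $(\mathbf y,\mathcal A_{j,s})$, from the standard Gaussian law. Let $\sigma_i$ and $v_i$ be the singular values and orthonormal right singular vectors of $\mu$. Put
$$a_i=E(\|X_{j+1}v_i\|^2\mid\mathbf y,\mathcal A_{j,s})/b_{j+1}.$$
The part of $X_{j+1}$ orthogonal to the rows of $O_{j+1}$ is independent noise. So $b_{j+1}(a_i-1)\ge\sigma_i^2-k$. By maximum entropy, the divergence is at least $(b_{j+1}/2)\sum_i(a_i-1-\log a_i)$.

For $q\in[0,1)$ we have $a-1-\log a\ge q(a-1)-c(q)$. Apply this with the eigenvalues $q_i$ of $Q$, ordered like the $\sigma_i$. Von Neumann's trace inequality gives
$$G(j+1,s)-G(j,s)\ge\tfrac12E\operatorname{tr}(Q\mu\mu^T)-\beta,\qquad\beta=\tfrac12\{b\,c(Q)+k^2\}. \tag{10}$$

Together, (9) and (10) say that
$$G(j,s)\le\tfrac12\{G(j+1,s)+G(j,s-1)\}+\beta/2 .$$
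Start a walk at $(0,m)$ that increases $j$ or decreases $s$ with equal probability. Stop it when $s=0$ or $j+s=M$. Its mean duration is at most $2m$. Since $j+s$ is a simple random walk, it reaches $M$ with probability at most $2m/(M-m)^2$.

We have $G(j,0)\le G(M,0)$ and $0\le G\le n\gamma$. Optional stopping gives
$$G(0,m)\le G(M,0)+m\beta+2mn\gamma/(M-m)^2 .$$
Finally, $m^{-1/2}\sum_{l>M-m}S_l$ can serve as $S$. ∎

Fix $Q$. We will show that
$$J\ge n\Psi(Q)-\frac d2c(Q)-o(n), \tag{11}$$
uniformly in $Q$. We may assume that $Q$ is diagonal. We may also assume $c(Q)\le2\gamma\alpha$, since (11) is otherwise trivial. Thus $\log\det(I-Q)^{-1}=O(\alpha)$.

Fix $\epsilon\in(0,1/9)$, an integer $M\ge1/\epsilon$, and $\eta\in(0,\epsilon/15)$. Put $m=\lfloor(1-\epsilon)M\rfloor$ and $\phi=(1-\epsilon)m/M\ge1-3\epsilon$. Define the diagonal matrices
$$Q'=\min(Q,1-\sqrt\epsilon),\qquad\Sigma_0=(I-Q)(I-\phi Q')^{-1},\qquad A_0=(I-\Sigma_0)^{1/2},$$
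where the minimum is taken eigenvalue by eigenvalue. Then $I-Q\preceq\Sigma_0\preceq I$. A scalar calculation gives
$$\log\det\Sigma_0^{-1}+c(Q')\le c(Q)+4k\sqrt\epsilon . \tag{12}$$
We will reveal $U$ to precision $\Sigma_0$, and apply Lemma B.7 with $Q'$ to what remains.

*Step 1: revealing a correlated frame.* Let $A=A_0+\eta\Sigma_0^{1/2}W\Sigma_0^{1/2}$, where $W$ is uniform on the unit ball of $k\times k$ matrices in operator norm. Then
$$I-AA^T=\Sigma_0^{1/2}C_1^2\Sigma_0^{1/2}$$
for a positive definite $C_1$ with $\|C_1-I\|\le3\eta$.

Take independent Haar frames $\Theta$ of size $k\times d$ and $U'$ of size $k\times(d-k)$. Complete $\Theta$ to an orthogonal matrix with rows $\Theta_\perp$. Realize the Haar frame $U$ as
$$U=A\Theta+\Sigma_0^{1/2}C_1U'\Theta_\perp .$$

For independent Haar frames, $U\Theta^T$ has density proportional to $\det(I-AA^T)^{(d-2k-1)/2}$ on the operator unit ball (Eaton, 1989, Chapter 7). The normalizing constant is at most the volume of that ball. Our construction changes only the law of $U\Theta^T$. It makes this law uniform on a set of relative volume $\eta^{k^2}(\det\Sigma_0)^k$. Consequently,
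$$I(U;\Theta)\le\frac d2\log\det\Sigma_0^{-1}+O(\eta kd)+o(n). \tag{13}$$
We also have $J\ge I(X,\Theta;\mathbf y)-I(U;\Theta)$.

*Step 2: separating the norm.* For each observation, put $v=\Theta x$, $x'=\Theta_\perp x$ and $\nu=\|x\|$. With independent $\xi\sim N(0,I_{d-k})$ and $\tilde\nu\sim\chi_{d-k}$, form
$$x^\circ=\sqrt{1-\epsilon}\,x'+\sqrt\epsilon\,\xi,\qquad x''=\tilde\nu\,x^\circ/\|x^\circ\| .$$
Then $x''$ is standard Gaussian and independent of $(v,\nu)$. Let $\mathcal V=(v_i,\nu_i,x_i'')_{i\le n}$. By data processing, $I(X,\Theta;\mathbf y)\ge I(\mathcal V;\mathbf y)$.

Condition on $(A,U',v,x^\circ,\tilde\nu)$. Then $x'\sim N(\sqrt{1-\epsilon}\,x^\circ,\epsilon I)$. The variable $\nu^2$ is a constant plus $\|U'x'\|^2$ plus an independent term. That term contains $\epsilon\chi^2_{d-2k-1}$ as an independent summand. The conditional variance of $\|U'x'\|^2$ has mean $O(k)$.

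By Lemma C.2, conditioning further on $\nu$ changes the law of $U'x'$ by $o(1)$ in mean total variation. Also $E\|U'(x^\circ-x'')\|^2=O(k/d)$. Thus the law of $U'x'$ given $(A,U',v,\nu,x'')$ is within $o(1)$ of $N(\sqrt{1-\epsilon}\,U'x'',\epsilon I)$.

In the notation of Lemma C.4, the conditional law of $y$ is therefore within $o(1)$ of $\Gamma(\mathbf A)w(\cdot\mid\cdot,\nu)$ evaluated at $(v,x'')$, where
$$\mathbf A=\big[A,\ \sqrt{1-\epsilon}\,\Sigma_0^{1/2}C_1U'\big].$$

*Step 3: passing to blocks.* Split the columns of $U'$ into $M$ blocks $U'_l$, whose sizes differ by at most one. The polar factors $O_l=(U_l'U_l'^T)^{-1/2}U'_l$ are independent Haar frames. Put $\bar U=M^{-1/2}(O_1,\dots,O_M)$.

Since $k=o(d)$, the standard singular value bounds for Gaussian matrices (Davidson and Szarek, 2001) give $\|U'-\bar U\|\le\eta$ with probability tending to one. Let
$$\mathbf A_*=\big[A_0,\ \sqrt{1-\epsilon}\,\Sigma_0^{1/2}\bar U\big].$$
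On that event we can write $\mathbf A-\mathbf A_*=\Sigma_0^{1/2}N$ and $N\mathbf A_*^T=N'\Sigma_0^{1/2}$, with $\|N\|,\|N'\|\le5\eta$.

For complex $\zeta$, the product of $\mathbf A_*+\zeta(\mathbf A-\mathbf A_*)$ with its adjoint is
$$I-\Sigma_0^{1/2}\big(\epsilon I-\zeta N'-\bar\zeta N'^T-|\zeta|^2NN^T\big)\Sigma_0^{1/2}.$$
This is at most $I$ when $|\zeta|\le\epsilon/(15\eta)$. Lemma C.4 gives $\|\Gamma(\mathbf A)-\Gamma(\mathbf A_*)\|\le30\eta/\epsilon$.

By Lemma C.2, $(v,\nu)$ is asymptotically independent, so this $L^2$ bound applies up to $o(1)$. Given $(A,U',\mathcal V)$, the labels are independent. We can thus couple $\mathbf y$ with labels
$$\tilde y_i\sim w\big(\cdot\mid A_0v_i+\Sigma_0^{1/2}(\sqrt{1-\epsilon}\,\bar Ux_i''+\sqrt\epsilon\,\xi_i),\ \nu_i\big),$$
where the $\xi_i\sim N(0,I_k)$ are fresh, so that $P(y_i\ne\tilde y_i)=O(\eta/\epsilon)+o(1)$. Lemma C.1(b) gives
$$I(\mathcal V;\mathbf y)\ge I(\mathcal V;\tilde{\mathbf y})-n\varpi(\eta/\epsilon)-o(n).$$

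*Step 4: comparison.* Apply Lemma B.7 to $\tilde{\mathbf y}$, with $Q'$, with $\Omega=(v_i,\nu_i)_{i\le n}$, and with the blocks of the $x_i''$. Here $mb\le d+M$.

If $\nu$ is made independent of $v$, the first argument of $w$ is standard Gaussian. Its conditional covariance given $v$ and the corresponding column of $S$ is $\Sigma_0(I-\phi Q')=I-Q$. Hence $I(\tilde{\mathbf y};\Omega,S)=n\Psi(Q)+o(n)$.

Collecting (12), (13) and the last two steps,
$$J\ge n\Psi(Q)-\frac d2c(Q)-n\Big\{2K\sqrt\epsilon+O(K\eta)+\varpi(\eta/\epsilon)+\frac{2\gamma}{\epsilon^2M}+o(1)\Big\}.$$
Let $d\to\infty$, then $\eta\to0$ and $M\to\infty$, and finally $\epsilon\to0$. This proves (11).

Inequalities (8) and (11) give (5) for index models. The reduction in Appendix B.1 completes the proof of Theorem 1. ∎

## Appendix C

**Lemma C.1.** *Let $\mathcal Y$ be finite.*

*(a) If the laws of $(V,y)$ and $(V',y')$ are within $\delta$ in total variation, with $y,y'\in\mathcal Y$, then $|H(y\mid V)-H(y'\mid V')|\le\varpi(\delta)$.*

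*(b) If $\mathbf y,\mathbf y'\in\mathcal Y^n$ and $n^{-1}\sum_iP(y_i\ne y_i')\le\delta$, then $|I(V;\mathbf y)-I(V;\mathbf y')|\le n\varpi(\delta)$.*

*Proof.* In (a), the laws of $V$ and $V'$ are within $\delta$, and the conditional laws are within $2\delta$ on average. Entropy is bounded and uniformly continuous on the simplex. For (b), bound $H(\mathbf y\mid\mathbf y')$ and $H(\mathbf y'\mid\mathbf y)$ by Fano's inequality, coordinate by coordinate. ∎

**Lemma C.2.** *Let $u$, $b$ and $\chi^2_p$ be independent, with $p\ge3$, and let $s>0$. The law of $(u,\ \psi(u)+b+s\chi_p^2)$ is within $C\{\operatorname{Var}\psi(u)\}^{1/2}/(s\sqrt p)$ of the product of its marginals in total variation. In particular, if $\dim V=o(d)$, then $P_Vz$ and $\|z\|$ are asymptotically independent.*

*Proof.* The $\chi^2_p$ density is unimodal and bounded by $C/\sqrt p$. A shift by $t$ therefore moves its law by at most $C|t|/\sqrt p$. Replace $\psi(u)$ by an independent copy. ∎

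The last assertion is a form of the approximation of Diaconis and Freedman (1987).

**Lemma C.3.** *For any law $P$ on $k\times d$ frames with rows $u_j$, where $k<d$,*
$$\mathrm{KL}(P\|\mathrm{Haar})\ge-\frac{d-k}2\sum_j\log(1-\|E_Pu_j\|^2).$$

*Proof.* For $\|m\|<1$, the function
$$u\mapsto\Big\{\frac{\sqrt{1-\|m\|^2}}{1-\langle m,u\rangle}\Big\}^p$$
is the Jacobian of a Möbius map of the sphere $S^p$. It is thus a probability density with respect to the uniform law. Use its logarithm in Donsker–Varadhan, and then apply Jensen's inequality. This shows that a law on $S^p$ with mean $m$ has divergence at least $-(p/2)\log(1-\|m\|^2)$ from the uniform law.

Under Haar measure, $u_j$ given the earlier rows is uniform on a sphere of dimension $d-j\ge d-k$. The chain rule and Jensen's inequality finish the proof. ∎

**Lemma C.4.** *For a $k\times d$ contraction $\mathbf A$, define the operator*
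$$\Gamma(\mathbf A)\psi(u)=E\psi\{\mathbf Au+(I-\mathbf A\mathbf A^T)^{1/2}\xi\},\qquad\xi\sim N(0,I_k),$$
*between the standard Gaussian $L^2$ spaces. Suppose that $0<\delta\le1$ and $\|\mathbf A_*+\zeta(\mathbf A-\mathbf A_*)\|\le1$ for all complex $|\zeta|\le1/\delta$. Then $\|\Gamma(\mathbf A)-\Gamma(\mathbf A_*)\|\le2\delta$.*

*Proof.* On Hermite polynomials of degree $j$, the operator $\Gamma(\mathbf A)$ acts as $(\mathbf A^T)^{\otimes j}$. The polynomial $\zeta\mapsto\{\mathbf A_*+\zeta(\mathbf A-\mathbf A_*)\}^{\otimes j}$ has norm at most one on the disc. The Schwarz lemma bounds the difference of its values at $0$ and $1$ by $2\delta$, for every $j$. ∎

**Lemma C.5.** *The channels $y=f(z)+\varepsilon$ with $Ef(z)^4\le B$ are quantizable.*

*Proof.* The laws of $f(z)$ with fourth moment at most $B$ form a weakly compact set. On this set, $I(f;f+\varepsilon)$ is continuous (Wu and Verdú, 2012). So is $I(f;[y])$, for every finite partition of the line into intervals. Along refining partitions that generate the Borel sets, $I(f;[y])$ increases to $I(f;y)$. By Dini's theorem the convergence is uniform. ∎
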